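\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{\textbf{Decidability of the first--order theory of the curve graph via subsurface projections}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give an algorithm which, given a surface and a first--order statement about its curve graph, decides whether the statement is true. The main step extends Watanabe's uniform local finiteness to definable sets of curves: such a set, if nonempty, contains a curve from a computable finite list, and if finite, has size bounded independently of its parameters. As an application, distance in the pants graph is computable. By the same method, every pseudo--Anosov map has a power with a geodesic axis in the pants graph.
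\end{abstract}

\section{\textbf{Introduction}}
Let $S=S_{g,n}$ be the orientable surface of genus $g$ with $n$ punctures, and assume that $\xi(S)=3g-3+n\geq 1$. A curve is an isotopy class of essential, non--peripheral simple closed curves, and $i(x,y)$ is the geometric intersection number. The curve graph $C(S)$ has the curves as vertices. Two distinct curves are adjacent if they are disjoint or, when $\xi(S)=1$, if they intersect as little as possible. We write $\Mod(S)$ for the group of orientation--preserving mapping classes which fix each puncture.

The problem we solve is whether the first--order theory of $C(S)$ is decidable. A first--order statement is built from adjacency and equality by Boolean operations and quantifiers over curves. Since $C(S)$ is locally infinite, even a quantifier over the neighbors of one curve cannot be checked by inspection. We show that every quantifier can nevertheless be restricted to a computable finite set. The proof allows a richer language, which we describe first.

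\begin{definition}[Bounded relations]
A relation $\rho\subseteq C(S)^m$ is \emph{bounded, of width at most $w$}, if it is $\Mod(S)$--invariant and any two entries of any tuple in $\rho$ intersect at most $w$ times. By a \emph{formula} we mean a first--order formula whose variables range over curves and whose atomic relations are bounded. Its \emph{width} is the largest width of these relations, and its \emph{rank} is the depth to which its quantifiers are nested. For a formula $\Phi(x_1,\dots,x_r,z)$ and a tuple of curves $\bar a=(a_1,\dots,a_r)$, we put
$$D(\Phi,\bar a)=\{z\in C(S)\mid \Phi(\bar a,z)\text{ holds}\}.$$
\end{definition}

\begin{example}\label{ex}
\begin{enumerate}
\item Equality, adjacency, and each relation $i(x,y)=j$ are bounded. So every statement in the language of graphs is a formula.
\item For fixed $j$, the condition $d_S(x,y)\leq j$ is an existential formula. So is the assertion that a given finite graph is an induced subgraph of $C(S)$.
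\item The assertion ``every curve $x$ has a curve at distance $j$ which is joined to $x$ by exactly one geodesic'' is a formula with alternating quantifiers.
\item The relation on $2\xi(S)$ curves saying that they form two pants decompositions which differ by an elementary move has width at most $2$. So statements about the pants graph are formulas.
\end{enumerate}
\end{example}

Our starting point is the following theorem. Subsurface projections and the distances $d_Y$ are reviewed in \S2.

\begin{theorem}[Watanabe \cite{W1}]\label{ulfp}
For $l>0$ and $k>1$ there is a computable number $N_S(l,k)$ with this property. Any set of more than $N_S(l,k)$ curves contains $k$ curves which cut a common subsurface $Y\subseteq S$ and are pairwise more than $l$ apart in $d_Y$.
\end{theorem}

Thus a family of curves is finite once its projections are under control. Watanabe obtains this control for tight geodesics from the Bounded Geodesic Image Theorem. We obtain it for the solutions of an arbitrary formula.

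\begin{theorem}[Local finiteness of definable sets]\label{main1}
If $D(\Phi,\bar a)$ is finite, then its size has a computable bound depending only on $S$ and $\Phi$. Given also $\bar a$, one can compute a finite set of curves which meets $D(\Phi,\bar a)$ unless $D(\Phi,\bar a)$ is empty.
\end{theorem}

Before stating the consequence for decidability, we review what was known.

Leasure \cite{Le} and Shackleton \cite{Sh1} showed that distance in $C(S)$ is computable. Further algorithms are due to Webb \cite{We}, Watanabe \cite{W2}, and Birman--Margalit--Menasco \cite{BMM}. These results decide the particular existential formulas $d_S(x,y)\leq j$.

Aougab--Biringer--Gaster \cite{ABG} gave an algorithm which recognizes the finite induced subgraphs of $C(S)$. Equivalently, the existential theory of $C(S)$ is decidable. This is the closest earlier result. We take from their work the idea of moving clusters of curves by mapping classes supported on a subsurface, and of then applying Watanabe's estimates.

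Disarlo--Koberda--de la Nuez Gonz\'alez \cite{DKN} began the study of the full theory of $C(S)$. They proved that it is $\omega$--stable and has a relative quantifier elimination, but they do not give a decision procedure. Mohammadi Khangheshlaghi--Tent \cite{MT} axiomatized the Farey graph, which is the case $\xi(S)=1$. For $\xi(S)\geq2$, as far as we know, decidability has been open already for sentences with one alternation of quantifiers. We prove

\begin{theorem}[Decidability]\label{main2}
The first--order theory of $C(S)$ is decidable, by a single algorithm which takes $S$ as part of its input. This remains true if we add constants for all curves and any finitely many decidable bounded relations.
\end{theorem}

We have not found the next statement in the literature, even for the distance alone.

\begin{corollary}\label{pants}
The pants graph of $S$ has decidable first--order theory, and its distance function is computable. One can decide whether two vertices are joined by finitely many geodesics. If they are, the number of geodesics has a computable bound depending only on $S$ and the distance.
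\end{corollary}

The surface has to be specified in Theorem \ref{main2}.

\begin{proposition}\label{allg}
No algorithm decides whether a given sentence in the language of graphs holds in $C(S_{g,0})$ for some $g\geq2$.
\end{proposition}

In \S6 we apply the method to long geodesics in the pants graph. Bowditch \cite{Bo} proved the analog of the next theorem for the curve graph, and Shackleton \cite{Sh2} treated the pants graph of $S_{0,5}$.

\begin{theorem}\label{axis}
Suppose $\xi(S)\geq2$. Every pseudo--Anosov map has a power which translates a bi--infinite geodesic of the pants graph. In particular, its stable translation length on the pants graph is rational.
\end{theorem}

Theorems \ref{main1} and \ref{main2} are restated in precise form in \S3, as Theorems \ref{A} and \ref{B}.

\section{\textbf{Background}}
\subsection{Curves}
An algorithm receives a curve as a normal curve in a triangulation of $S$. Intersection numbers are computable, and so are distances in curve graphs \cite{Le,Sh1}. For each $S$ we construct and fix a finite set $\mu$ of curves which fills $S$. We put
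$$\|z\|=\sum_{u\in\mu}i(u,z),\qquad \iota=\sum_{\{u,u'\}\subseteq\mu}i(u,u').$$
For every $B$, the curves with $\|z\|\leq B$ form a finite set which can be listed. A number is called computable if an algorithm finds it from $S$ and the other indicated data.

\subsection{Subsurface projections}
We follow Masur--Minsky \cite{MM2}. A \emph{subsurface} $Y$ is either a connected essential subsurface with $\xi(Y)\geq1$, possibly $S$ itself, or an annulus around a curve. A curve \emph{misses} $Y$ if it can be isotoped off $Y$, and \emph{cuts} $Y$ otherwise. Every subsurface is cut by some curve of $\mu$.

A curve $x$ which cuts $Y$ has a nonempty projection $\pi_Y(x)\subseteq C(Y)$. If $Y$ is not an annulus, it is obtained by surgery of the components of $x\cap Y$ along $\partial Y$. If $Y$ is an annulus, it consists of the lifts of $x$ which cross the annular cover. For curves or sets of curves with nonempty projections, we put
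$$d_Y(A,B)=\diam\big(\pi_Y(A)\cup\pi_Y(B)\big).$$
This satisfies the triangle inequality. We write $\Mod(Y)\subseteq\Mod(S)$ for the subgroup of classes supported in $Y$.

The following facts are standard. See \cite{MM1}, \cite[\S2]{MM2}, and, for the description of twisting by collars, \cite[\S3]{Mi}.

\begin{lemma}\label{facts}
There is a universal integer $\kappa\geq3$ such that the following hold for curves $x,y$ which cut $Y$.
\begin{enumerate}
\item Every element of $\Mod(Y)$ fixes the curves which miss $Y$ and preserves $d_Y$. There is $f\in\Mod(Y)$ with $d_Y(x,f^jx)\to\infty$ as $j\to\infty$.
\item Suppose $Y$ is not an annulus, and $x,y,\partial Y$ are pairwise in minimal position. For any components $\alpha$ of $x\cap Y$ and $\beta$ of $y\cap Y$, we have $d_Y(x,y)\leq\kappa(|\alpha\cap\beta|+1)$.
\item Suppose $Y$ is an annulus. Take a hyperbolic metric in which its core has length $1$, and let $Y\cong(\mathbb R/\mathbb Z)\times[0,1]$ be the standard collar. The geodesics $x$ and $y$ meet $Y$ in spanning arcs. Let $t(\alpha)\in\mathbb R$ be the horizontal displacement of such an arc $\alpha$. For components $\alpha$ of $x\cap Y$ and $\beta$ of $y\cap Y$, the numbers $d_Y(x,y)$ and $|t(\alpha)-t(\beta)|$ differ by at most $\kappa$. The Dehn twist $T$ about the core satisfies $d_Y(x,T^jx)\leq|j|+\kappa$.
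\item In all cases, $d_Y(x,y)\leq\kappa(i(x,y)+1)$. In particular, $\diam\pi_Y(\mu)\leq\kappa(\iota+1)$.
\end{enumerate}
\end{lemma}

\subsubsection{Two theorems on subsurface projections}
Theorem \ref{ulfp} bounds the number of curves with small projections. To list these curves we use its companion for intersection numbers, which is a consequence of Watanabe's effective version of the Choi--Rafi formula \cite{CR}.

\begin{theorem}[\cite{W2}]\label{int}
There is a computable function $I_S$ such that $i(x,y)\leq I_S(K)$ whenever $d_Y(x,y)\leq K$ for every subsurface $Y$ cut by both $x$ and $y$.
\end{theorem}

The second theorem is needed only in \S6.

\begin{theorem}[Bounded Geodesic Image Theorem \cite{MM2}]\label{bgi}
There is $M$ such that, if every vertex of a geodesic from $x$ to $y$ in $C(S)$ cuts $Y\neq S$, then $d_Y(x,y)\leq M$.
\end{theorem}

\section{\textbf{Outline}}
We now state the two main theorems with their constants. For a rank $q$ and a width $w$, put
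$$R(q,w)=2^q\kappa(w+1).$$

\begin{thmx}[Theorem \ref{main1}]\label{A}
Let $\Phi(x_1,\dots,x_r,z)$ be a formula of rank at most $q$ and width at most $w$, where $r\geq1$. Let $\bar a\in C(S)^r$ and $D=D(\Phi,\bar a)$.
\begin{enumerate}
\item If $D$ is finite, then $|D|\leq N_S\big(2R(q,w),\,r+1\big)$.
\item From $S,q,w$ and $\bar a$ one can compute $B$ with the following properties. If $D$ is nonempty, then $\|z\|\leq B$ for some $z\in D$. If $D$ is finite, then $\|z\|\leq B$ for all $z\in D$.
\end{enumerate}
\end{thmx}

The assumption $r\geq1$ is harmless, since we may add a parameter which does not occur in $\Phi$.

\begin{thmx}[Theorem \ref{main2}]\label{B}
There is an algorithm whose input is a surface $S$, a formula $\Phi$, a bound for its width, decision procedures for its atomic relations, and a tuple of curves $\bar a$, and which decides whether $\Phi(\bar a)$ holds. If $\Phi$ has one further free variable, it decides whether $D(\Phi,\bar a)$ is finite, and lists this set if so.
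\end{thmx}

In \S4 we deduce Theorem \ref{B} and its applications from Theorem \ref{A}.

The proof of Theorem \ref{A}, in \S5, has two steps. Lemma \ref{reglue} says that a formula cannot detect how curves are placed relative to each other in a subsurface, as long as they are far apart there. Lemma \ref{short} says that a curve which is very far from $\mu$ in a subsurface can be shortened while it stays far from $\mu$ there. Hence a shortest solution of a formula has bounded projections, and Theorem \ref{int} applies to it.

The first step is a back--and--forth argument in which the radius doubles with each quantifier, as in Gaifman's locality theorem \cite{Ga}. Here it is run in the curve graph of an arbitrary subsurface. Deciding a theory by bounding its quantifiers is the method of Ferrante--Rackoff \cite{FR}.

\section{\textbf{Theorem \ref{A} implies Theorem \ref{B}}}

\begin{proof}[Proof of Theorem \ref{B}]
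We evaluate $\Phi(\bar a)$ by recursion on $\Phi$. Atomic formulas are decidable by assumption, Boolean operations present no difficulty, and $\forall$ is $\neg\exists\neg$. To evaluate $\exists z\,\Psi(\bar a,z)$, compute the number $B$ of Theorem \ref{A} for $\Psi$ and $\bar a$. List the curves $z_1,\dots,z_m$ with $\|z_j\|\leq B$, and evaluate each $\Psi(\bar a,z_j)$. By Theorem \ref{A}, the formula holds if and only if one of these does.

By Theorem \ref{A} again, $D(\Psi,\bar a)$ is infinite if and only if
$$\exists z\,\big(\Psi(\bar a,z)\wedge z\neq z_1\wedge\dots\wedge z_m\neq z\big).$$
This is a formula with parameters $\bar a,z_1,\dots,z_m$, so we can evaluate it. If it fails, then $D(\Psi,\bar a)$ consists of those $z_j$ for which $\Psi(\bar a,z_j)$ holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{pants}]
Represent a vertex of the pants graph by a tuple of $\xi(S)$ curves. Being a vertex, representing the same vertex, and representing adjacent vertices are decidable relations of width at most $2$. So each statement about the pants graph translates into a formula, and Theorem \ref{B} decides it.

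In particular we can test, for $j=0,1,2,\dots$, whether two given vertices are joined by a path of length $j$. The pants graph is connected \cite{HT}, so this finds their distance $d$.

Let $D$ be the set of curves which occur in some path of length $d$ between the two vertices. It is defined by a formula depending only on $S$ and $d$, with the endpoints as parameters. There are finitely many geodesics if and only if $D$ is finite, and then there are at most $|D|^{\xi(S)(d+1)}$ of them. Now apply Theorem \ref{B} and Theorem \ref{A}(1).
\end{proof}

The same proof works for any connected graph whose vertices are finite sets of curves of a fixed size and whose vertices and edges are described by decidable bounded relations. Examples are the Hatcher--Thurston graph and, when they are connected, the graphs of separating and of nonseparating curves.

\begin{proof}[Proof of Proposition \ref{allg}]
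By the theorem of Trakhtenbrot, in Lavrov's form \cite{La}, no algorithm decides whether a sentence $\sigma$ is satisfied by some finite simple graph. We reduce this problem to ours.

Let $X(x,y)$ be the set of curves $z$ with $i(z,x)=i(z,y)=0$. Let $\sigma^*$ say that there are curves $x,y,x',y'$ such that
\begin{itemize}
\item $X(x,y)$ is nonempty and its elements are pairwise disjoint, and
\item $\sigma$ holds in the graph on $X(x,y)$ in which two distinct curves are joined when some curve of $X(x',y')$ intersects both.
\end{itemize}
This is a sentence in the language of graphs. If it holds in $C(S_{g,0})$, then $\sigma$ has a model with at most $3g-3$ vertices.

Conversely, let $G$ be a finite simple graph satisfying $\sigma$. Take an annulus with core $\alpha_v$ for each vertex $v$, and an annulus with core $\beta_e$ for each edge $e$. Plumb the annuli of $v$ and $e$ once whenever $v\in e$. Glue a connected surface of genus two along all the boundary components, obtaining a closed orientable surface. Then $\alpha_v$ intersects $\beta_e$ exactly when $v\in e$. Each of the multicurves $\{\alpha_v\}$ and $\{\beta_e\}$ has connected complement of genus at least two. Let $x,y$ fill the first complement, and let $x',y'$ fill the second. Then $X(x,y)=\{\alpha_v\}$ and $X(x',y')=\{\beta_e\}$, so $\sigma^*$ holds.
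\end{proof}

\section{\textbf{The proof of Theorem \ref{A}}}
We start with the operation which formulas cannot detect.

\begin{definition}[Regluing]
Let $Y$ be a subsurface and $R>0$. Two tuples of curves $\bar x=(x_1,\dots,x_m)$ and $\bar x'=(x'_1,\dots,x'_m)$ are related by a \emph{$(Y,R)$--regluing} if there are $f_1,\dots,f_m\in\Mod(Y)$ such that
\begin{itemize}
\item $x_j'=f_jx_j$ for every $j$, and
\item whenever $x_j$ and $x_k$ both cut $Y$ and $f_j\neq f_k$, we have
$$d_Y(x_j,x_k)>R\quad\text{and}\quad d_Y(x_j',x_k')>R.$$
\end{itemize}
\end{definition}

This relation is symmetric, since $x_j$ cuts $Y$ if and only if $x_j'$ does. The next lemma is the main observation of the paper.

\begin{lemma}\label{reglue}
Tuples related by a $(Y,R(q,w))$--regluing satisfy the same formulas of rank at most $q$ and width at most $w$.
\end{lemma}

\begin{proof}
We use induction on $q$, for tuples of all lengths at once.

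\underline{Base case, $q=0$}: It suffices to treat atomic formulas. Suppose a subtuple of $\bar x$ belongs to a relation $\rho$ of width at most $w$. By Lemma \ref{facts}(4), any two of its entries which cut $Y$ are at most $\kappa(w+1)=R(0,w)$ apart in $d_Y$. So all these entries are moved by the same $f\in\Mod(Y)$. The remaining entries miss $Y$, and are fixed by all of $\Mod(Y)$. Hence the corresponding subtuple of $\bar x'$ is the image of ours under $f$, and it belongs to $\rho$ by invariance. The converse follows by symmetry.

\underline{Inductive step}: Put $R=R(q,w)$, and suppose $\bar x$ and $\bar x'$ are related by a $(Y,2R)$--regluing with maps $f_j$.

We claim that for every curve $z$ there is $f\in\Mod(Y)$ such that $(\bar x,z)$ and $(\bar x',fz)$ are related by a $(Y,R)$--regluing, with maps $f_1,\dots,f_m,f$.

Given the claim, the inductive hypothesis shows that $\exists z\,\Psi(\bar x,z)$ implies $\exists z\,\Psi(\bar x',z)$ for every $\Psi$ of rank at most $q$ and width at most $w$. The converse holds by symmetry. Formulas of rank at most $q+1$ are Boolean combinations of such formulas and atomic ones, so the lemma follows.

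\emph{Proof of the claim.} If $z$ misses $Y$, take $f$ to be the identity. Otherwise there are two cases.

\underline{Case 1}: Some $x_j$ cuts $Y$ and has $d_Y(z,x_j)\leq R$. Take $f=f_j$, so that also $d_Y(fz,x_j')\leq R$. If $x_k$ cuts $Y$ and $f_k\neq f$, then
\begin{align*}
d_Y(z,x_k)&\geq d_Y(x_j,x_k)-d_Y(z,x_j)>R,\\
d_Y(fz,x'_k)&\geq d_Y(x'_j,x'_k)-d_Y(fz,x'_j)>R.
\end{align*}

\underline{Case 2}: Every $x_j$ which cuts $Y$ has $d_Y(z,x_j)>R$. By Lemma \ref{facts}(1), we can choose $f\in\Mod(Y)$ with $d_Y(fz,x_j')>R$ for all these $j$.
\end{proof}

Next we shorten curves. We treat annuli first, in a form which is also suitable for \S6.

\begin{lemma}\label{annulus}
For every $L\geq0$ there is a computable $K_0(L)$ with this property. Let $Y$ be an annulus with Dehn twist $T$, and let $X$ be a nonempty set of curves which cut $Y$. If $\diam\pi_Y(X)\leq L$ and $d_Y(\mu,X)>K_0(L)$, then one of the two maps $f=T^{\pm3}$ satisfies $\|fz\|<\|z\|$ for all $z\in X$.
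\end{lemma}

\begin{proof}
Use the metric and the collar of Lemma \ref{facts}(3). The displacements of the spanning arcs coming from $\mu$ lie in an interval of length at most $\kappa(\iota+2)$. Those of the arcs coming from $X$ lie in an interval of length at most $L+\kappa$. If $K_0(L)$ is large enough, in terms of these two lengths and $\kappa$, then the intervals are at least $4$ apart. Say that the second lies above the first, the other case being symmetric. Let $f=T^{\pm3}$ be the map, supported in $Y$, which lowers displacements by $3$.

Fix $z\in X$, and fix $u\in\mu$ which cuts $Y$. Let $\alpha$ and $\beta$ be components of $u\cap Y$ and $z\cap Y$, and put $s=t(\beta)-t(\alpha)\geq4$. The arcs $\alpha$ and $\beta$ cross at least $s-1$ times. Now straighten all the arcs of $u\cap Y$ and $f(z\cap Y)$ in the flat coordinates of $Y$, fixing their endpoints. The straightened $\alpha$ and $f\beta$ cross at most $(s-3)+1=s-2$ times. Nothing has changed outside $Y$, so $i(u,fz)<i(u,z)$.

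If $u\in\mu$ misses $Y$, then $fu=u$ and $i(u,fz)=i(u,z)$. Summing over $\mu$ proves the lemma.
\end{proof}

\begin{lemma}\label{short}
For every $R\geq0$ there is a computable $K\geq R$ with this property. If $z$ cuts $Y$ and $d_Y(\mu,z)>K$, then there is $f\in\Mod(Y)$ such that
$$\|fz\|<\|z\|\quad\text{and}\quad d_Y(\mu,fz)>R.$$
\end{lemma}

\begin{proof}
\underline{Suppose $Y$ is an annulus}: Apply Lemma \ref{annulus} with $X=\{z\}$ and $L=\kappa$. By Lemma \ref{facts}(3), $d_Y(\mu,fz)\geq d_Y(\mu,z)-3-\kappa$. So any $K\geq K_0(\kappa)+R+3+\kappa$ works.

\underline{Suppose $Y$ is not an annulus}: Put the curves of $\mu$, the curve $z$, and $\partial Y$ pairwise in minimal position, without triple points, and with the curves that miss $Y$ outside $Y$. Let $U$ be the set of components of $u\cap Y$, for all $u\in\mu$. Let $Z$ be the set of components of $z\cap Y$. Both sets are nonempty, and consist of essential arcs or non--peripheral curves of $Y$.

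We claim that there are a computable $C=C(S,R)$ and a homeomorphism $f$ supported in $Y$ such that
$$d_Y(\mu,fz)>R\qquad\text{and}\qquad|\alpha\cap f\beta|\leq C+8\quad\text{for all }\alpha\in U,\ \beta\in Z.$$

Assume the claim, and take $K\geq\kappa(\iota+C+10)$. For all $\alpha\in U$ and $\beta\in Z$, Lemma \ref{facts}(2) and (4) give
$$K<d_Y(\mu,z)\leq\kappa(\iota+1)+\kappa(|\alpha\cap\beta|+1).$$
Hence $|\alpha\cap\beta|>C+8\geq|\alpha\cap f\beta|$. So our representative of $fz$ crosses $\mu$ fewer times inside $Y$ than $z$ does, and it agrees with $z$ outside $Y$. Since $z$ was in minimal position with each curve of $\mu$, we get $\|fz\|<\|z\|$.

\emph{Proof of the claim.} Choose a thin collar of $\partial Y$ in $Y$, in which the arcs of $U$ and $Z$ are vertical and pairwise disjoint. Let $Y'$ be $Y$ with this collar removed. If $Y=S$, there is no collar and $Y'=S$. We first define $f$ on $Y'$.

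The sets $U$ and $Z$ may be very large, but only because they contain parallel arcs. The members of $Z$ are disjoint. So $Z$ is obtained from a system $Z_0$ of at most $3|\chi(S)|$ disjoint arcs, or from a single curve $Z_0$, by replacing arcs with bands of parallel copies.

The members of $U$ have at most $\iota$ crossings in total, so at most $2\iota$ of them are crossed by another member. At most $|\mu|$ of them are closed curves. The uncrossed arcs lie in at most $3|\chi(S)|$ isotopy classes. Two consecutive uncrossed arcs of one class cobound a rectangle, and at most $\iota$ of these rectangles contain other members of $U$. Hence $U$ is also obtained by taking parallel copies of arcs, from a system $U_0$ whose numbers of members and of crossings are bounded in terms of $S$ and $\mu$.

Label the boundary components and punctures of $Y'$. Up to orientation-- and label--preserving homeomorphism there are only finitely many possibilities for $(Y',U_0)$ and for $(Y',Z_0)$, and we can list models which cover all of them. Consider a model $U_0$ and a model $Z_0$ on the same labelled surface. Choose a curve obtained by surgery from a member of $U_0$, and a curve obtained by surgery from a member of $Z_0$. Search for an orientation-- and label--preserving homeomorphism $h$ such that $hZ_0$ is transverse to $U_0$, and such that $h$ takes the second curve to distance more than $R$ from the first. The search ends by Lemma \ref{facts}(1), and because distances in curve graphs are computable. Let $C$ be the largest value of $|U_0\cap hZ_0|$ among the finitely many pairs of models.

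Identify $(Y',U_0)$ with its model by a homeomorphism which carries $U$ to parallel copies very close to $U_0$. Do the same, by a second homeomorphism, for $(Y',Z_0)$ and $Z$. Composing these identifications with $h$ gives a homeomorphism $f$ of $Y'$. It preserves the orientation and the labels, and
$$|\alpha\cap f\beta\cap Y'|\leq C\quad\text{for all }\alpha\in U,\ \beta\in Z.$$

It remains to extend $f$ over the collar. On each circle $\mathbb R/\mathbb Z$ of $\partial Y'$, choose the lift $\tilde f$ with $\tilde f(0)\in[0,1)$. Then $|\tilde f(\theta)-\theta|<2$ for all $\theta$. Interpolate linearly between $\tilde f$ on $\partial Y'$ and the identity on $\partial Y$, and extend by the identity outside $Y$. The image of a vertical segment of the collar crosses a given vertical segment at most twice. An arc has two ends, so the collar adds at most $8$ crossings to each pair $\alpha,f\beta$.

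Finally, $\pi_Y(fz)$ depends only on the isotopy classes of the components of $fZ$, with endpoints free to move on $\partial Y$. So $d_Y(\mu,fz)>R$ by the choice of $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Put $R=R(q,w)$. Say that a curve $z$ is \emph{remote in $Y$} if $z$ cuts $Y$ and $d_Y(z,a_j)>R$ for every $a_j$ which cuts $Y$. Suppose $f\in\Mod(Y)$, and both $z$ and $fz$ are remote in $Y$. Then $(\bar a,z)$ and $(\bar a,fz)$ are related by a $(Y,R)$--regluing, with the identity as the map for each $a_j$. By Lemma \ref{reglue},
\begin{equation}\label{move}
z\in D\iff fz\in D.
\end{equation}

\underline{The first statement}: Suppose some $z\in D$ is remote in some $Y$. Take $f$ as in Lemma \ref{facts}(1). The curves $f^jz$ are remote in $Y$ for all large $j$, so $D$ is infinite by \eqref{move}.

Therefore, if $D$ is finite, then
\begin{equation}\label{near}
\text{whenever $z\in D$ cuts $Y$, some $a_j$ cuts $Y$ and has }d_Y(z,a_j)\leq R.
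\end{equation}
Among any $r+1$ curves of $D$ which cut $Y$, two are then within $R$ of the same $a_j$, and so within $2R$ of each other. Theorem \ref{ulfp} gives $|D|\leq N_S(2R,r+1)$.

\underline{The second statement}: Put $L=\kappa(\iota+1)+\kappa(\max_j\|a_j\|+1)$. By Lemma \ref{facts}(4), $d_Y(\mu,a_j)\leq L$ whenever $a_j$ cuts $Y$. Consequently, any curve $z$ which cuts $Y$ and has $d_Y(\mu,z)>R+L$ is remote in $Y$. Let $K\geq R+L$ be the constant which Lemma \ref{short} gives for $R+L$, and put
$$B=|\mu|\cdot I_S(K).$$
By Theorem \ref{int}, a curve $z$ has $\|z\|\leq B$ if $d_Y(\mu,z)\leq K$ for every $Y$ which it cuts. If $D$ is finite, then \eqref{near} shows that every $z\in D$ satisfies this condition.

Suppose now only that $D$ is nonempty, and choose $z\in D$ with $\|z\|$ least. Assume that $z$ cuts some $Y$ with $d_Y(\mu,z)>K$. Lemma \ref{short} gives $f\in\Mod(Y)$ with $\|fz\|<\|z\|$ and $d_Y(\mu,fz)>R+L$. Both $z$ and $fz$ are remote in $Y$, so $fz\in D$ by \eqref{move}. This contradicts the choice of $z$. Hence there is no such $Y$, and $\|z\|\leq B$.
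\end{proof}

\section{\textbf{Untwisted geodesics in the pants graph}}
In this section $\xi(S)\geq2$, and $d$ is the distance in the pants graph. The bounds in Theorem \ref{A} grow with the formula, and hence with the length of a geodesic. Along a pseudo--Anosov orbit they can be made independent of the length, for the following class of geodesics.

\begin{definition}[Untwisted geodesics]
A geodesic $Q_0,\dots,Q_N$ in the pants graph is \emph{untwisted} if it minimizes $\sum_j\sum_{z\in Q_j}\|z\|$ among the geodesics with the same endpoints.
\end{definition}

Any two vertices are joined by an untwisted geodesic. We say that a set of curves cuts $Y$ if one of its members does. A pants decomposition cuts every subsurface except the annuli around its own curves. By Lemma \ref{facts}(4), adjacent pants decompositions $Q,Q'$ which both cut $Y$ have $d_Y(Q,Q')\leq3\kappa$.

We recall a standard consequence of Theorem \ref{bgi}.

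\begin{lemma}\label{quasi}
Let $X_0,\dots,X_N$ be finite sets of curves, all of which cut $Y\neq S$. Suppose that any two curves of $X_j\cup X_{j+1}$ intersect at most $c$ times, and that $d_S(X_j,X_k)\geq|j-k|/c-c$ for all $j,k$. Then $\diam\pi_Y(\bigcup_jX_j)$ is bounded in terms of $S$ and $c$.
\end{lemma}

\begin{proof}
Choose $x_j\in X_j$ cutting $Y$. These curves form a quasi--geodesic in $C(S)$, which is hyperbolic \cite{MM1}. So there is $\rho=\rho(S,c)$ such that, for $j<k$, every geodesic from $x_j$ to $x_k$ stays within $\rho$ of $\{x_j,\dots,x_k\}$. Let $\gamma$ be a component of $\partial Y$. The indices $j$ with $d_S(x_j,\gamma)\leq\rho+1$ lie in an interval of bounded length. If $j$ and $k$ lie on the same side of this interval, or if there are no such indices, then every vertex of a geodesic from $x_j$ to $x_k$ intersects $\gamma$, and Theorem \ref{bgi} applies. Across the interval, and within each $X_j$, use Lemma \ref{facts}(4).
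\end{proof}

Fix a pseudo--Anosov map $\phi$ and a pants decomposition $P$. We use two known facts.
\begin{itemize}
\item The orbits of $\phi$ in $C(S)$ are quasi--geodesics \cite{MM1}. By Lemma \ref{quasi}, $d_Y(\mu,\phi^k\mu)$ is then bounded independently of $k\in\mathbb Z$ and $Y\neq S$.
\item There is $E$ such that every geodesic of the pants graph between two points of the orbit $\{\phi^kP\}$ stays within $E$ of this orbit. This is due to Behrstock \cite{Be}; see also \cite[\S4]{BrMM}.
\end{itemize}

\begin{proposition}\label{finite}
There is a finite set $F$ of pants decompositions such that, for every $m>0$, all vertices of all untwisted geodesics from $P$ to $\phi^mP$ lie in $\bigcup_{k\in\mathbb Z}\phi^kF$.
\end{proposition}

\begin{proof}
Here ``bounded'' means bounded in terms of $S,\phi$ and $P$ only. Let $Q_0,\dots,Q_N$ be such a geodesic, and choose $k_j$ with $d(Q_j,\phi^{k_j}P)\leq E$. Then
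$$|j-j'|\leq2E+|k_j-k_{j'}|\,d(P,\phi P),$$
while $d_S(Q_j,Q_{j'})$ is bounded below by a linear function of $|k_j-k_{j'}|$ with positive slope. So the $Q_j$ satisfy the intersection and distance hypotheses of Lemma \ref{quasi}, with $c$ bounded.

Let $Y$ be an annulus with core $\gamma$, and let $J$ be a maximal interval of indices $j$ with $\gamma\notin Q_j$. Let $X$ be the set of curves of $\bigcup_{j\in J}Q_j$ which cut $Y$. By Lemma \ref{quasi}, $\diam\pi_Y(X)\leq L$ for a bounded $L$.

We claim that $d_Y(\mu,X)$ is bounded. If $J$ contains $0$ or $N$, this follows from the bound on $d_Y(\mu,\phi^k\mu)$. Otherwise the vertices just before and just after $J$ contain $\gamma$, so they are fixed by the Dehn twist about $\gamma$. Applying a power of this twist to all $Q_j$ with $j\in J$ therefore gives another geodesic with the same endpoints. Since our geodesic is untwisted, Lemma \ref{annulus} shows that $d_Y(\mu,X)\leq K_0(L)$.

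Now let $z\in Q_j$ cut a subsurface $Y$. If $Y$ is an annulus, then $d_Y(\phi^{k_j}\mu,z)$ is bounded, by the claim and the bound on $d_Y(\mu,\phi^k\mu)$. If $Y$ is not an annulus, the same conclusion holds because $d_Y(\phi^{k_j}P,Q_j)\leq3\kappa(E+1)$. So the curves $\phi^{-k_j}z$ have bounded distance from $\mu$ in every subsurface which they cut. By Theorem \ref{ulfp} with $k=2$, there are only finitely many such curves. Let $F$ be the set of pants decompositions made from them.
\end{proof}

The last step is a version of an argument of Delzant, which is also used in \cite{Bo}.

\begin{proof}[Proof of Theorem \ref{axis}]
Let $\Lambda$ be the subgraph of the pants graph spanned by $\bigcup_k\phi^kF$. For any vertices $Q,Q'$, we have $d(Q,\phi^kQ')\to\infty$ as $|k|\to\infty$. So $\langle\phi\rangle$ acts freely on $\Lambda$, and the quotient is a finite graph. A closed walk in the quotient lifts to a path from some $Q$ to $\phi^sQ$. We call $s$ its shift.

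A closed walk decomposes into closed walks which repeat no vertex other than their endpoint, and lengths and shifts add. There are finitely many walks of the latter kind. Among those with positive shift, let $\lambda\in\mathbb Q$ be the least ratio of length to shift. Then every closed walk of shift $m>0$ has length at least $\lambda m$. By Proposition \ref{finite}, $d(P,\phi^mP)\geq\lambda m$ for all $m>0$. Hence the stable translation length $\tau$ of $\phi$ satisfies $\tau\geq\lambda$.

A walk which realizes $\lambda$ lifts to a path of length $\lambda s$ from some $Q$ to $\phi^sQ$, with $s>0$. For every $j>0$,
$$js\lambda\geq d(Q,\phi^{js}Q)\geq js\tau\geq js\lambda.$$
Thus $\tau=\lambda$, and the translates of this path by the powers of $\phi^s$ form a bi--infinite geodesic.
\end{proof}

We close with three questions. The first is prompted by the fact that we have made no attempt to keep the constants small.

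\begin{question}
For a fixed surface $S$, what is the computational complexity of the first--order theory of $C(S)$?
\end{question}

Write $T_x$ for the Dehn twist about $x$. The relation $T_x(y)=z$ is invariant but not bounded, so the proof of Lemma \ref{reglue} does not apply to it.

\begin{question}
Does the theory remain decidable when this relation is added?
\end{question}

\begin{question}
Is the stable translation length of a reducible mapping class on the pants graph always rational?
\end{question}

\end{document}
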